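\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Computing Orbit Closures of Translation Surfaces\\ and Deciding the Lattice Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\begin{abstract}
Take a translation surface glued from triangles with algebraic vertices. We give an algorithm that always halts and computes its $GL_2^+(\R)$-orbit closure, in any genus and with any number of marked points. In particular, it is decidable whether the surface is a Veech surface. The algorithm certifies an upper bound for the closure by a finite system of Delaunay cells, and a matching lower bound by finitely many Hodge star operators along the orbit. As an application, one can decide whether two algebraic points of a rational polygon with algebraic vertices are joined by a billiard trajectory.
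\end{abstract}

\tableofcontents

\section{Introduction}
Let $X$ be a translation surface, that is, a compact Riemann surface with a nonzero holomorphic 1-form $\omega$ and a nonempty finite set $\Sigma$ of labelled marked points containing the zeros of $\omega$. The class of $\omega$ in $H^1(X,\Sigma;\C)$ gives local coordinates on the stratum of $X$, and the group $G=GL_2^+(\R)$ acts on the stratum. Many properties of straight lines on $X$, and of billiards in rational polygons, are governed by the closure of the orbit $GX$. The basic structure theorem is due to Eskin, Mirzakhani and Mohammadi \cite{EM}, \cite{EMM}.

\begin{theorem}\label{emm}
Every orbit closure $M$ is, locally in period coordinates, a finite union of spaces $V_\C=V\otimes\C$, where the $V\subset H^1(X,\Sigma;\R)$ are real subspaces of the same dimension. Its area one locus carries an ergodic $SL_2(\R)$-invariant probability measure of Lebesgue class. Every closed $G$-invariant subset of a stratum is a finite union of orbit closures.
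\end{theorem}

We call these subspaces $V$ the \emph{branches} of $M$ at the given point. The theorem does not say how to find them. To make this a finite problem, call $X$ \emph{algebraic} if it is given by gluing triangles whose vertices have real algebraic coordinates, with $\Sigma$ as the set of vertices.

\begin{question}\label{q}
Is there an algorithm that computes the orbit closure of an algebraic translation surface? Can one at least decide whether its Veech group is a lattice?
\end{question}

Recognizing Veech surfaces and computing Veech groups are both on the problem list \cite{HMSZ}. In genus two, orbit closures are classified by McMullen \cite{Mc}. The Veech group of a square-tiled surface is computed in \cite{Sc}. The algorithms of Bowman \cite{Bo}, Mukamel \cite{Mu} and Edwards, Sanderson and Schmidt \cite{ESS} find the Veech group provided that it is a lattice, and \cite{CEFL} finds the periodic points in that case. Criteria such as the recent one in \cite{GF} involve all saddle connection directions and do not give a finite test. \\

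For general surfaces, Wright's cylinder deformation theorem \cite{W2} produces tangent vectors to the orbit closure. It is used in \cite{MiW} to find triangles whose unfoldings have dense orbits, and in the computer search of Delecroix, R\"uth and Wright \cite{DRW}. Such a search gives lower bounds, with no general rule for when to stop. In another direction, Baldi and Urbanik \cite{BU} give an algorithm that lists the maximal atypical orbit closures in a stratum as algebraic varieties. Its input is a stratum, and the passage from a polygon to an algebraic curve is transcendental. To our knowledge, both parts of Question \ref{q} have remained open. We answer them.

\begin{theorem}\label{main}
There is an algorithm that, given an algebraic translation surface $X$, halts and outputs $\overline{GX}$ as a finite union of explicit semialgebraic sets in period coordinates. In particular, it computes the tangent space, dimension, rank and field of definition of $\overline{GX}$, and it decides whether another algebraic surface belongs to $\overline{GX}$.
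\end{theorem}

The closure $\overline{GX}$ has a single branch $T$ at $X$, and $T$ is defined over a number field. So there are countably many candidates $V$ for $T$, and we have to recognize the right one in finite time. There are three steps. \\

The first step certifies $T\subset V$. We continue $V$ through the Delaunay cells of the stratum. If only finitely many cells occur, they form a closed invariant set. We prove that this does happen for $V=T$, by bounding the homology classes of Delaunay edges near the boundary of moduli space. Encoding invariant loci by flips of triangulations is an existing idea: see \cite{Bo}, \cite{Mu}, and the veering triangulations of \cite{BDGGS} and of Delecroix's software \texttt{veerer}. A related finiteness statement for other charts appears in \cite{Do}. \\

The second step certifies $T=V$. The Hodge star operators of all the surfaces in $GX$ act on the cohomology of $X$, and by a theorem of Filip they preserve $T$ and its Galois conjugates. Using the computation of the algebraic hull by Eskin, Filip and Wright, we show that they generate an algebra large enough to exclude every smaller subspace, except in one case that linear algebra settles. Subspaces preserved by the Hodge star along an orbit were introduced by Matheus and Wright \cite{MW} under the name of Hodge--Teichm\"uller planes. \\

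The third step is numerical. The condition from the second step says that certain determinants are nonzero, so it can be verified from approximations with error bounds. \\

Theorem \ref{main} has the following consequences.

\begin{theorem}\label{veech}
It is decidable whether the Veech group of an algebraic translation surface is a lattice.
\end{theorem}

\begin{theorem}\label{illum}
There is an algorithm that, given a polygon with algebraic vertices and angles in $\pi\Q$, and two distinct interior points with algebraic coordinates, decides whether a billiard trajectory joins the two points.
\end{theorem}

As usual, a trajectory ends when it hits a vertex. Tokarsky \cite{To} found rational polygons in which some pairs of points are not joined. Leli\`evre, Monteil and Weiss \cite{LMW} related this phenomenon to orbit closures, and we use their observation that illumination is an open invariant condition. \\

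We obtain no bound on the running time of these algorithms, and we do not compute the Veech group when it is not a lattice. \\

Section 2 states the results that we quote. Sections 3 and 4 carry out the first two steps. Section 5 proves the three theorems above, and section 6 gives examples. The third step is in the appendix.

\section{Hodge Theory on Orbit Closures}
Let $p:H^1(X,\Sigma;\R)\to H^1(X;\R)$ be the natural map, and let $\langle\ ,\ \rangle$ be the intersection form on $H^1(X;\R)$. The \emph{tautological plane} $P_X\subset H^1(X,\Sigma;\R)$ is spanned by $\re\omega$ and $\im\omega$. It lies in every branch at $X$.

For $a\in H^1(X,\Sigma;\R)$, let $\alpha$ be the harmonic form representing $p(a)$, and define
$$J_X(a)=[*\alpha]\in H^1(X,\Sigma;\R).$$
The operator $J_X$ depends continuously on $X$ and vanishes on $\ker p$. On $H^1(X;\R)$ it induces the usual Hodge star, which preserves the intersection form. The Hodge inner product is $\langle a,J_Xb\rangle$. \\

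For a subspace $V$ defined over a number field $k$ and an embedding $\sigma$ of $k$, we write $V^\sigma$ for the Galois conjugate subspace.

\begin{theorem}\label{filip}
Let $V$ be a branch of an orbit closure $M$ at a point $Y$.
\begin{enumerate}
\item[(1)] \textup{(\cite{W1}, \cite{F1}, \cite{AEM})} The spaces $V$ and $p(V)$ have the same field of definition $k$, a totally real number field. The space $p(V)$ is symplectic. Half its dimension is called the rank.
\item[(2)] \textup{(\cite{F1}, \cite{F2})} For every $\sigma:k\to\R$ we have $J_YV^\sigma\subset V^\sigma$.
\item[(3)] \textup{(\cite{F2})} $M$ is an algebraic subvariety of the stratum.
\end{enumerate}
\end{theorem}

Part (2) combines Filip's theorems on real multiplication and on the splitting of mixed Hodge structures. The first says that $p(V^\sigma)$ is a Hodge substructure. The second says that if a holomorphic form has absolute class in $p(V^\sigma)_\C$, then its relative class lies in $V^\sigma_\C$. \\

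Let $H_\sigma\subset GL(V^\sigma)$ be the group of maps that are the identity on $V^\sigma\cap\ker p$, are symplectic on $p(V^\sigma)$ and, if $\sigma=\mathrm{id}$, preserve $P_Y$.

\begin{theorem}[\cite{EFW}]\label{hull}
The algebraic hull of the Kontsevich--Zorich cocycle over $M$ on the bundle with fiber $V^\sigma$ is $H_\sigma$. Consequently, almost every fiber of a measurable $SL_2(\R)$-invariant subbundle of $\End(V^\sigma)$ is stable under conjugation by $H_\sigma$.
\end{theorem}

\begin{remark}
These results are often stated for strata without regular marked points. The general case follows by passing to a finite cover ramified over every marked point. Pullback on cohomology is injective and rational, commutes with $p$ and $J$, and scales the intersection form.
\end{remark}

From now on we fix an algebraic surface $X$ and put $N=\overline{GX}$ and $P=P_X$. The points at which $N$ has exactly one branch form an invariant open subset of $N$ of full measure. The orbit of $X$ meets this subset, so $N$ has exactly one branch at $X$. We denote it by $T$.

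\section{The Global Geometry of $N$}
In this section we construct a finite certificate for the inclusion $T\subset V$, and prove that $V=T$ has such a certificate.

\subsection{Delaunay cells}
Let $(S,\Sigma)$ be the oriented topological surface underlying $X$. Triangulations of $S$ have vertex set $\Sigma$, and may have loops and multiple edges. Isomorphisms preserve the orientation and the labels. There are finitely many triangulations up to isomorphism.

Given a triangulation $\tau$, a class $z\in H^1(S,\Sigma;\C)$ assigns a vector to each oriented edge. Let $U_\tau$ be the open set where all triangles are nondegenerate and positively oriented. Gluing them gives a surface $\pi_\tau(z)$, and $\pi_\tau$ is locally a period chart. The triangulation is \emph{Delaunay} at $z$ if, for every edge, the two opposite angles have sum at most $\pi$. An edge where equality holds is \emph{cocircular}. The Delaunay condition defines a semialgebraic set $D_\tau$, closed in $U_\tau$.

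We recall the standard facts from \cite{MS} and \cite{BS}. Every surface has a canonical decomposition into convex polygons, each inscribed in an immersed disc with no marked point in its interior. Its Delaunay triangulations are exactly the subdivisions of this decomposition by diagonals. Hence they are finite in number, and any two are related by flips of cocircular edges. One of them can be found from any triangulation by the flip algorithm.

\begin{lemma}\label{stable}
Let $z\in D_\tau$. For $w$ near $z$, every Delaunay triangulation of $\pi_\tau(w)$, viewed on $S$, is a Delaunay triangulation of $\pi_\tau(z)$.
\end{lemma}

\begin{proof}
The polygons of the canonical decomposition at $z$ remain strictly convex at $w$. Their sides still satisfy the strict Delaunay inequality, however the polygons are triangulated. Give each polygon a planar Delaunay triangulation. The result is Delaunay at $w$, and flips of cocircular edges never remove a side of a polygon.
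\end{proof}

A \emph{cell} is a triple $(\tau,V,C)$, where $V\subset H^1(S,\Sigma;\R)$ is a subspace defined over the real algebraic numbers and $C$ is a connected component of $V_\C\cap D_\tau$. Two cells $(\tau,V,C)$ and $(\tau',V,C')$ are \emph{adjacent} if $\tau'$ is obtained from $\tau$ by flipping an edge that is cocircular at some point of $C\cap C'$.

Write $X=\pi_{\tau_0}(z_0)$ with $z_0\in D_{\tau_0}$. Let $V\supset P$ be defined over the real algebraic numbers, and let $C_0$ be the component of $V_\C\cap D_{\tau_0}$ containing $z_0$. Define $\LL(V)$ to be the collection of cells obtained from $(\tau_0,V,C_0)$ by adjacencies and isomorphisms, and put
$$|\LL(V)|=\bigcup_{(\tau,V',C)\in\LL(V)}\pi_\tau(C).$$
We call $V$ \emph{admissible} if
\begin{enumerate}
\item[(a)] $\LL(V)$ has finitely many isomorphism classes, and
\item[(b)] every cell $(\tau_0,V',C)\in\LL(V)$ with $z_0\in C$ has $V'=V$.
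\end{enumerate}

Connected components of a semialgebraic set over the real algebraic numbers are computable, and emptiness is decidable \cite{BPR}. So we can list the cells adjacent to a given cell, and we can test two cells for isomorphism. Starting with $(\tau_0,V,C_0)$, keep adding adjacent cells until no new isomorphism class appears. This process halts exactly when (a) holds, and then (b) is a finite check. Thus \emph{there is a procedure that halts if and only if $V$ is admissible.}

\begin{lemma}\label{upper}
If $V$ is admissible, then $|\LL(V)|$ is closed and $G$-invariant, $T\subset V$, and $V$ is a branch at $X$ of some orbit closure.
\end{lemma}

\begin{proof}
Take any $\tau$ and $z\in D_\tau$. Let $V_1,\dots,V_s$, where $s\geq0$, be the subspaces in the cells $(\tau,V_i,C)\in\LL(V)$ with $z\in C$. We claim that
\begin{equation}\label{germ}
\pi_\tau^{-1}|\LL(V)|=(V_1)_\C\cup\dots\cup(V_s)_\C\quad\text{near }z.
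\end{equation}
Let $\tau_1,\dots,\tau_m$ be the Delaunay triangulations at $z$. They are related by flips of edges that are cocircular at $z$. Hence, for each $j$, the cells of $\LL(V)$ over $\tau_j$ that contain $z$ have exactly the subspaces $V_1,\dots,V_s$.

Let $w$ be near $z$. By Lemma \ref{stable}, $\pi_\tau(w)\in|\LL(V)|$ if and only if $w$ lies in a cell of $\LL(V)$ over some $\tau_j$. There are finitely many such cells and each is closed in $U_{\tau_j}$, so only those containing $z$ matter. This gives one inclusion in (\ref{germ}). Conversely, if $w\in(V_i)_\C$, then $w\in(V_i)_\C\cap D_{\tau_j}$ for some $j$. This set has finitely many components, each closed in $U_{\tau_j}$. So $w$ lies in the component containing $z$, and (\ref{germ}) follows.

By (\ref{germ}), the set $|\LL(V)|$ is closed. Each $(V_i)_\C$ is $G$-invariant. So for $Y\in|\LL(V)|$, the set of $A\in G$ with $AY\in|\LL(V)|$ is open and closed, and therefore equals $G$. In particular $N\subset|\LL(V)|$. By (b), the germ of $|\LL(V)|$ at $z_0$ is $V_\C$, and so $T\subset V$. Finally, $|\LL(V)|$ is a finite union of orbit closures by Theorem \ref{emm}, and one of their branches at $z_0$ must be $V$.
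\end{proof}

\subsection{Finiteness}
An orbit closure has finitely many branches over a compact set. We need the same over the noncompact sets $D_\tau$.

\begin{theorem}\label{finite}
Let $M$ be an orbit closure. Up to isomorphism, there are finitely many pairs $(\tau,V)$ such that $V$ is a branch of $M$ at some point of $D_\tau$.
\end{theorem}

\begin{proof}
By Theorem \ref{filip} (3), $M$ is algebraic. Add a level structure, normalize, and apply stable reduction \cite{dJ} and resolution of singularities. We obtain a smooth projective variety $\overline B$, an open subset $B$ with normal crossing complement, and a family of stable pointed curves over $\overline B$. Over $B$ this family is smooth and has an algebraic relative 1-form $\omega$. It gives surfaces $Y_b\in M$ with a locally constant family of branches $V_b$, and every branch at every point of $M$ occurs.

By compactness we may work over a small polydisc $\Delta$ around a point $b_0\in\overline B$, with $B\cap\Delta=\{b_1\cdots b_s\neq0\}$. We will shrink $\Delta$ several times. The set $B\cap\Delta$ is covered by finitely many sectors $\Omega$, on which each of $\arg b_1,\dots,\arg b_s$ ranges over an interval of length less than $2\pi$. Over $\Omega$, parallel transport identifies the groups $H_1(Y_b,\Sigma;\Z)$, and $V_b$ is constant. It is therefore enough to show that \emph{the Delaunay edges of the surfaces $Y_b$, $b\in\Omega$, represent finitely many homology classes.} All bounds below are uniform in $b\in\Omega$. \\

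\emph{Step 1: collars and thick parts.} Near each node of the central fiber, the family has an equation $uv=t(b)$, valid on a neighborhood of $|u|,|v|\leq1$ that contains no marked point. We may take $t$ to be a monomial in $b_1,\dots,b_s$. So $\arg t$ has a bounded continuous determination on $\Omega$. For $0<\delta\leq1$, call $\{|u|,|v|<\delta\}$ the \emph{$\delta$-collar}, and let $K(\delta)$ be the complement of all the $\delta$-collars. For fixed $\delta$ and small $\Delta$, the surfaces $K(\delta)$ form a smoothly trivial family over $\Delta$. We choose a trivialization that preserves the marked points and the coordinates $u$, $v$.

Near a component of $K(\delta)$ the total space is smooth over $\Delta$. There the divisor of $\omega$ is supported on the marked sections and the hypersurfaces $b_i=0$. Hence $\omega$ is a Laurent monomial in $b$ times a form that is holomorphic over all of $\Delta$ and vanishes only at marked points. In particular, the flat metric on this component, after rescaling, extends continuously to $b=b_0$. \\

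\emph{Step 2: shortest paths wind a bounded amount in a collar.} On a collar, $\omega$ has no zeros, so
$$\omega=c\,u^\nu e^{h(u)}\frac{du}{u},$$
where $c=c(b)\ne0$, $\nu\in\Z$, and the Laurent series $h$ has no constant term. By Step 1, $h$ is bounded on the circles $|u|=1$ and $|v|=1$. Cauchy's estimates give $h=O(|u|+|v|)$ on the $\frac12$-collar. Choose $\delta$ such that $|h|<\frac12$ on the $\delta$-collar, and put $w=\log u=x+iy$.

Suppose $\nu\neq0$. Along a straight segment in the $\delta$-collar, the quantity $\arg\dot w+\nu y+\im h$ is a constant $\theta$ modulo $2\pi$. So $\dot y<0$ on the levels where $\theta-\nu y\equiv-\pi/2$, and $\dot y>0$ on the levels where $\theta-\nu y\equiv\pi/2$. The segment cannot cross the former upwards or the latter downwards. Hence $y$ changes by at most $2\pi$ between its ends.

Suppose $\nu=0$. The mean of $e^h$ over the circle $|u|=|v|$ tends to $1$ as $t\to0$. So we can write $\omega=c'(1+m(u))\,du/u$, where $m$ is bounded and has no constant term. Let $\mu$ be the primitive of $m\,du/u$ with no constant term. As before, $m$ and $\mu$ are $O(|u|+|v|)$, and after decreasing $\delta$ we have $|m|,|\mu|<\frac12$ on the $\delta$-collar. The flat coordinate $W=w+\mu$ is then injective on the strip covering this collar. It commutes with translation by $2\pi i$ and moves points by less than $\frac12$. Therefore the $\delta$-collar contains a flat cylinder, bounded by two level sets of $\re W$, which contains the $e^{-2}\delta$-collar. A shortest path of $Y_b$ inside the smaller collar is also shortest in this cylinder. So $\im W$ changes by at most $\pi$ along it, and $y$ changes by at most $\pi+1$.

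Take one $\delta$ for all the nodes and put $\epsilon=e^{-2}\delta$. In both cases, $y$ changes by at most $2\pi$ along a shortest path contained in an $\epsilon$-collar. \\

\emph{Step 3: a fixed model.} Let $S_0$ be obtained from $K(\epsilon)$ by attaching one annulus $[0,1]\times\R/2\pi\Z$ for each node, and fix a Riemannian metric on $S_0$. Map $Y_b$ to $S_0$ by the trivialization on $K(\epsilon)$ and by
$$x+iy\longmapsto(\xi,\ y-\xi\arg t)$$
on each collar. Here $\xi$ is the affine function of $x$ that equals $0$ on $|u|=\epsilon$ and $1$ on $|v|=\epsilon$. These homeomorphisms depend continuously on $b\in\Omega$, so they induce parallel transport on homology. Call a path in $Y_b$ \emph{bounded} if its image is homotopic, with fixed ends, to a path of bounded length in $S_0$. By Step 2 and the bound on $\arg t$, shortest paths contained in an $\epsilon$-collar are bounded.

Cover $K(\epsilon)$ by finitely many closed discs $F_1,\dots,F_q$, each inside a larger disc $F_i'\subset K(\epsilon/2)$. Choose them so that, for the rescaled metric at $b_0$, the diameter of $F_i$ in $F_i'$ is smaller than its distance to $\partial F_i'$. By Step 1 this remains true for all $b$ after shrinking $\Delta$. A shortest path with both ends in $F_i$ then stays in $F_i'$. The maps $K(\epsilon/2)\to S_0$ are uniformly Lipschitz, so such a path is bounded. \\

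\emph{Step 4: conclusion.} Follow any shortest path in $Y_b$ until it first meets some $F_i$, and then up to its last point in that $F_i$. Repeat with the discs not yet used. This cuts the path into at most $q$ pieces with both ends in one disc, and at most $q+1$ pieces whose interiors lie in $\epsilon$-collars. So every shortest path is bounded.

A Delaunay edge is a chord of an immersed disc whose radius is the distance from its center to $\Sigma$. It is homotopic to the union of two radii, and these are shortest paths. Hence Delaunay edges are bounded. Paths of bounded length in $S_0$ with ends in $\Sigma$ represent finitely many classes in $H_1(S_0,\Sigma;\Z)$.
\end{proof}

\begin{theorem}\label{adm}
The subspace $T$ is admissible, and $|\LL(T)|=N$.
\end{theorem}

\begin{proof}
By Theorem \ref{filip} (1), $T$ is defined over a real number field. For any $V$ of the same dimension as $T$, the points of $V_\C\cap U_\tau$ at which $V$ is a branch of $N$ form an open subset. This subset is also closed, because $N$ is locally a finite union of subspaces of that dimension. So if $V$ is a branch of $N$ at one point of a cell $(\tau,V,C)$, it is a branch at every point of the cell. This holds for the initial cell of $\LL(T)$, and it passes to adjacent and isomorphic cells. Therefore $|\LL(T)|\subset N$.

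Condition (a) now follows from Theorem \ref{finite}, since a semialgebraic set has finitely many components. Condition (b) holds because $T$ is the only branch at $X$. Lemma \ref{upper} gives $N\subset|\LL(T)|$.
\end{proof}

\section{The Local Geometry of $N$}
Let $V$ be admissible. By Lemma \ref{upper} we have $P\subset T\subset V$, and Theorem \ref{filip} applies to both $T$ and $V$. Let $k$ be the field of definition of $V$ and let $r$ be its rank. In this section we give a criterion for $T=V$. \\

For $A\in G$, the affine map $X\to AX$ identifies the cohomology groups of the two surfaces. So we may regard $J_{AX}$ as an operator on $H^1(X,\Sigma;\R)$. Let $\A_X$ be the real span of all nonempty products of the operators $J_{AX}$, $A\in G$. Its elements vanish on $\ker p$. They preserve $P$ and, by Theorem \ref{filip} (2), all Galois conjugates of $T$ and $V$. Since the Hodge star is symplectic, they also preserve
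$$Q=\{a\in V:\ \langle p(a),p(P)\rangle=0\}.$$
Note that $V=P\oplus Q$.

Call an $\A_X$-invariant subspace $W$ \emph{saturated} if every endomorphism of $W$ that vanishes on $W\cap\ker p$ is the restriction of an element of $\A_X$. Equivalently,
\begin{equation}\label{sat}
\dim\,(\A_X|_W)\ \geq\ \dim W\cdot\dim p(W).
\end{equation}
If $W$ is saturated, then every $\A_X$-invariant subspace of $W$ that is not contained in $\ker p$ equals $W$.

Since $X$ is algebraic, the plane $p(P)$ is defined over a number field. It has finitely many Galois conjugates in $H^1(X;\C)$.

\begin{theorem}\label{crit}
We have $T=V$ if and only if one of the following holds.
\begin{enumerate}
\item[(I)] $r=1$, $k=\Q$, and $V$ is the smallest rational subspace containing $P$.
\item[(II)] $r=1$, $k\neq\Q$, and $V^\sigma$ is saturated for some $\sigma:k\to\R$.
\item[(III)] $r\geq2$, $Q$ is saturated, and some Galois conjugate of $p(P)_\C$ is not $\A_X$-invariant.
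\end{enumerate}
\end{theorem}

\subsection{Sufficiency}
If $r=1$, then $p(P)=p(T)=p(V)$, so $T$ has field of definition $k$ by Theorem \ref{filip} (1). In case (I), $T$ is a rational subspace containing $P$, and hence $T=V$. In case (II), $T^\sigma$ is an invariant subspace of $V^\sigma$ that is not contained in $\ker p$. So $T^\sigma=V^\sigma$, and again $T=V$.

In case (III) we have $p(T)\neq p(P)$, because all conjugates of $p(T)$ are invariant. Since $T=P\oplus(T\cap Q)$, the invariant subspace $T\cap Q$ is not contained in $\ker p$. It therefore equals $Q$, and $T=V$.

\subsection{Necessity}
Now assume $V=T$. The points $z$ with $\pi_{\tau_0}(z)\in GX$ are dense in a neighborhood of $z_0$ in $T_\C$. The next three lemmas complete the proof of Theorem \ref{crit}.

\begin{lemma}
If $r=1$ and $k=\Q$, then $T$ is the smallest rational subspace containing $P$.
\end{lemma}

\begin{proof}
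Otherwise some $\gamma\in H_1(X,\Sigma;\Z)$ vanishes on $P$ but not on $T$. Since $p(T)$ is a rational plane, the absolute periods of $z\in T_\C$ near $z_0$ form a lattice $\Lambda_z\subset\C$, which depends continuously on $z$.

On $X$, every integral relative cycle with the same boundary as $\gamma$ has its period in the lattice of absolute periods. This property is $G$-invariant. So $z(\gamma)\in\Lambda_z$ for a dense set of $z\in T_\C$ near $z_0$. But $z_0(\gamma)=0$ and these lattices are uniformly discrete. Hence $z(\gamma)=0$ for all $z\in T_\C$ near $z_0$, a contradiction.
\end{proof}

\begin{lemma}
The space $T^\sigma$ is saturated for every $\sigma\neq\mathrm{id}$. If $r\geq2$, then $Q$ is saturated.
\end{lemma}

\begin{proof}
Let $Y\in N$ have a single branch $T_Y$, and define $\A_Y$ and $Q_Y$ as for $X$. Put $W_Y=T_Y^\sigma$ in the first case. In the second case put $W_Y=Q_Y$ and $\sigma=\mathrm{id}$. By (\ref{sat}) and the continuity of $J$, the set of $Y$ for which $W_Y$ is saturated is open in $N$. It is also invariant. As $GX$ is dense in $N$, it suffices to find one such $Y$.

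The spaces $\A_Y|_{T_Y^\sigma}$ are invariant under $SL_2(\R)$ by construction. They depend measurably on $Y$, since products of the $J_{AY}$ with $A$ rational already span $\A_Y$. By ergodicity they form a measurable subbundle. By Theorem \ref{hull}, we can choose $Y$ such that $\A_Y|_{T_Y^\sigma}$ is stable under conjugation by $H_\sigma$. Write $W=W_Y$ and $R=W\cap\ker p$. The algebra $\mathcal B=\A_Y|_W$ is then normalized by
$$Sp(p(W))\ltimes\Hom(p(W),R).$$

The element $\Pi=-J_Y^2|_W$ of $\mathcal B$ vanishes on $R$ and induces the identity on $p(W)$. For $n\in\Hom(p(W),R)$, regarded as an endomorphism of $W$, we thus have $\Pi n=0$ and $n\Pi=n$. So
$$(1+n)\,\Pi\,(1+n)^{-1}=\Pi+n,$$
and $\mathcal B$ contains $\Hom(p(W),R)$.

The image of $\mathcal B$ in $\End(p(W))$ is a subalgebra normalized by $Sp(p(W))$. It contains the Hodge star, a nonzero element of the simple Lie algebra $\mathfrak{sp}(p(W))$. Hence it contains this whole Lie algebra, which generates $\End(p(W))$ as an associative algebra. Adding the two dimensions gives (\ref{sat}).
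\end{proof}

\begin{lemma}\label{rank}
If all Galois conjugates of $p(P)_\C$ are $\A_X$-invariant, then $N$ has rank one.
\end{lemma}

\begin{proof}
Let $e$ be the symplectic projection of $H^1(X;\R)$ onto $p(P)$. Its matrix in an integral basis has entries in a number field $F$. For each $\rho:F\to\C$, the conjugate $e^\rho$ is the symplectic projection onto a conjugate plane. Each $J_{AX}$ preserves this plane and its symplectic complement, so it commutes with $e^\rho$.

For $f\in F$ put
$$E_f=\sum_{\rho}\rho(f)\,e^\rho.$$
This is a rational operator. It is self-adjoint for the intersection form and commutes with every $J_{AX}$. Hence it is symmetric for the Hodge inner product of every $AX$. Its norm for that inner product is its spectral radius, which does not depend on $A$.

Choose a $\Q$-basis $f_1,\dots,f_d$ of $F$ such that all $E_{f_i}$ are integral. The matrix $(\rho(f_i))$ is invertible, so $e$ is a fixed linear combination of the $E_{f_i}$. Suppose $AX\cong\pi_{\tau_0}(z)$, with $z$ in a fixed compact neighborhood of $z_0$. This isomorphism carries the $E_{f_i}$ to endomorphisms of $H^1(S;\Z)$ of bounded norm, and there are finitely many of these. It carries $e$ to the projection onto the plane spanned by $p(\re z)$ and $p(\im z)$. So only finitely many such planes occur. These $z$ are dense in a neighborhood of $z_0$ in $T_\C$, which forces $\dim p(T)=2$.
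\end{proof}

\section{The Algorithm and Its Applications}
We need one more ingredient, which is proved in the appendix.

\begin{lemma}\label{num}
Given an algebraic surface $Y$ and a rational $\varepsilon>0$, one can compute the matrix of $J_Y$ in an integral basis with error less than $\varepsilon$.
\end{lemma}

\subsection{Orbit closures}
\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be admissible. We can compute $r$, $k$, $Q$ and all the conjugate subspaces exactly, and we can decide (I) by linear algebra over number fields.

By continuity, $\A_X$ is spanned by products of the $J_{AX}$ with $A\in GL_2^+(\Q)$. These surfaces $AX$ are algebraic, so Lemma \ref{num} applies to them. Inequality (\ref{sat}) holds if and only if some minor of size $\dim W\cdot\dim p(W)$, formed from the restrictions to $W$ of finitely many such products, is nonzero. Likewise, a plane fails to be invariant if and only if some $3\times3$ minor, formed from a basis of the plane and the image of a basis vector under one $J_{AX}$, is nonzero. Run through all these minors with increasing precision. If one is nonzero, we eventually prove it. So there is a procedure that halts if and only if one of (I), (II), (III) holds. By Theorem \ref{crit}, it halts if and only if $V=T$.

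Now enumerate all subspaces $V\supset P$ defined over the real algebraic numbers. For each of them run the admissibility procedure, followed by the procedure above, and interleave these computations. Only the one for $V=T$ can halt, and it does halt by Theorems \ref{adm} and \ref{crit}. Output $T$ and representatives of the cells of $\LL(T)$. Their images cover exactly $N$, by Theorem \ref{adm}.

The dimension, rank and field of definition are read off from $T$. To test whether an algebraic surface $Y$ lies in $N$, list its Delaunay triangulations and compare their edge vectors with the finitely many cells.
\end{proof}

\subsection{Veech surfaces}
\begin{proof}[Proof of Theorem \ref{veech}]
By a theorem of Smillie, cf.\ \cite{SW}, the Veech group of $X$ is a lattice if and only if $GX$ is closed. This is equivalent to $\dim T=2$, which we can check by Theorem \ref{main}.
\end{proof}

\begin{remark}
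Here affine maps are required to preserve $\Sigma$. To ignore regular marked points in genus at least two, first search through the saddle connections between the zeros of $\omega$ until a triangulation with only those vertices is found. When the group is a lattice, generators can be computed by \cite{Mu} or \cite{ESS}.
\end{remark}

\subsection{Illumination}
\begin{lemma}\label{edge}
Two distinct points $x,y\in\Sigma$ are joined by a saddle connection on $X$ if and only if they are joined by an edge of $\tau$ for some cell $(\tau,V,C)\in\LL(T)$.
\end{lemma}

\begin{proof}
Having a saddle connection from $x$ to $y$ is an open and $G$-invariant condition. If a cell has such an edge, the condition holds somewhere on $N$, and so it holds at $X$.

Conversely, let $\gamma$ be such a saddle connection. A sufficiently thin solid ellipse with major axis $\gamma$ develops into $X$ and meets $\Sigma$ only at the two ends of $\gamma$. Choose $A\in G$ taking this ellipse to a disc. Then $\gamma$ is an edge of every Delaunay triangulation of $AX$, and $AX\in|\LL(T)|$.
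\end{proof}

\begin{proof}[Proof of Theorem \ref{illum}]
Unfold the polygon to a translation surface. Mark all preimages of the vertices and of the two given points $x$ and $y$. The reflections in the sides have algebraic matrices, so the resulting surface is algebraic. A trajectory from $x$ to $y$ contains a subtrajectory from $x$ to $y$ that meets neither point in between. Such subtrajectories correspond to saddle connections from a preimage of $x$ to a preimage of $y$. Compute $\LL(T)$ and apply Lemma \ref{edge} to each pair of preimages.
\end{proof}

\begin{remark}
If we also mark the preimages of a given finite set of other algebraic points, the same proof decides whether this set blocks all trajectories from $x$ to $y$.
\end{remark}

\section{Examples}
The following examples show the roles of the three cases of Theorem \ref{crit}. \\

\textbf{Example 1: covers of a torus.}
Suppose that $\omega$ is pulled back from an elliptic curve, so that $p(P)$ is rational. By Lemma \ref{rank}, $N$ has rank one. We are in case (I), and $T$ is the smallest rational subspace containing $P$. For a square-tiled surface this is $P$ itself. For the square torus with marked points $0$, $x$ and $2x$, where $x=(\sqrt2,0)$, it is a hyperplane in the 4-dimensional space $H^1(X,\Sigma;\R)$. \\

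\textbf{Example 2: a point on a Veech surface.}
Take a Veech surface with trace field $k\neq\Q$, normalized to have periods in $k^2$. Mark one more point $x$ with coordinates in $k$. Then $P$ is defined over $k$ for every such $x$. But $T=P$ only when $x$ is periodic, and there are finitely many periodic points \cite{GHS}. For the other points $\dim T=3$. So the smallest $k$-subspace containing $P$ gives the wrong answer, and the extra dimension is certified by case (II). \\

\textbf{Example 3: the Arnoux--Yoccoz surface.}
This genus three surface has a pseudo-Anosov affine map, and its tautological plane is defined over a cubic field. Its orbit closure is nevertheless the whole hyperelliptic locus in $\mathcal H^{\mathrm{odd}}(2,2)$, by \cite{HLM}. This is an instance of case (III). \\

Our proof of termination uses compactness and ergodicity, and it leaves the following open.

\begin{question}
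Is there an explicit bound for the number of cells of $\LL(T)$ in terms of the number of triangles of $X$ and the degrees and heights of their coordinates?
\end{question}

\section{Appendix}
Here we prove Lemma \ref{num}. The method is the usual finite element approximation. The symplectic structure supplies the error bound.

\begin{proof}
Let $\tau_m$ be obtained from the given triangulation of $Y$ by cutting each triangle into four similar ones, $m$ times. For $a\in H^1(Y;\R)$, consider the closed forms in the class $a$ that are locally differentials of continuous functions, affine on the triangles of $\tau_m$. Let $\alpha_m$ be the one of least $L^2$ norm, and put $q_m(a)=\|\alpha_m\|^2$. The quadratic form $q_m$, and the form $\alpha_m$ for rational $a$, are computed exactly by linear algebra.

Let $\alpha$ be the harmonic form in the class $a$, and put $q(a)=\|\alpha\|^2$. Harmonic forms are orthogonal to exact forms, so
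$$\|\alpha_m-\alpha\|^2=q_m(a)-q(a).$$
We have $\alpha-\alpha_0=df$, where $f$ is continuous, has finite energy, and is smooth on each triangle away from its vertices. Such a function can be approximated in energy by functions that are constant near $\Sigma$, and then by their affine interpolants on $\tau_m$. Hence $q_m$ decreases to $q$.

In an integral basis we have $\det q=1$, because the intersection form is unimodular and the Hodge star is symplectic. The eigenvalues of $q_m$ relative to $q$ are at least $1$, and their product is $\det q_m$. So $q_m\leq(\det q_m)\,q$, and
$$\|\alpha_m-\alpha\|^2\leq(\det q_m-1)\,q_m(a).$$
The right side is computable and tends to zero. Therefore $\alpha_m+i*\alpha_m$ approximates the holomorphic form $\varphi=\alpha+i*\alpha$ in $L^2$ with a known error.

It remains to find the periods of $\varphi$ along the edges, whose imaginary parts give $J_Y$. Cut each edge into finitely many segments, each inside a small open metric disc centered at a regular point or at a cone point. Such a disc has an explicit conformal coordinate $\zeta$ onto the unit disc, namely a root of the rescaled flat coordinate. If $\varphi=\phi(\zeta)\,d\zeta$ there, the Bergman reproducing formula gives
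$$\int_{\zeta_1}^{\zeta_2}\varphi=\frac1\pi\int_{|\zeta|<1}\phi(\zeta)\left(\frac{\zeta_2}{1-\zeta_2\bar\zeta}-\frac{\zeta_1}{1-\zeta_1\bar\zeta}\right)d\mathrm{Area}.$$
The kernel is bounded and explicit. Replacing $\varphi$ by $\alpha_m+i*\alpha_m$ on the right changes the integral by at most a known multiple of the $L^2$ error. The new integrand is bounded and piecewise elementary, so its integral can be evaluated to any precision.
\end{proof}

\end{document}
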